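\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\tS}{\tilde S}
\newcommand{\tV}{\tilde V}
\newcommand{\tw}{\tilde w}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\proof}{\noindent\emph{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\DeclareMathOperator{\tr}{tr}
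\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}

\begin{document}

\title{Large partitions, vertex operators,\\ and harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines the exponential growth rate of the matrix elements of vertex
operators between two large partitions, for complex values of the parameters.
When the parameters are positive, these matrix elements count tableaux or
tilings, and their growth is governed by a limit shape. When the parameters are
complex, the terms cancel and there is no underlying random surface. We show that
a variational principle holds nevertheless. The place of the limit shape is taken
by a harmonic map from a punctured disk to a Euclidean building.

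\subsection{}

We work in the infinite wedge space, with the notation of Okounkov \cite{O}. The
operators are $\GG_N=\Gamma_-(Nt)\,\Gamma_+(Nt')$, where $N\to\infty$, and their
matrix elements are
\begin{equation}\label{G}
G_N(\la,\mu)=(\GG_N v_\mu,v_\la)=\sum_\nu s_{\la/\nu}(Nt)\,s_{\mu/\nu}(Nt')\,.
\end{equation}
Here the skew Schur functions are written in the Miwa variables. Set
$$
H(z)=\exp\sum_{j\ge1}t_jz^j\,,\qquad g(z)=H(z)\exp\sum_{j\ge1}t'_jz^{-j}\,.
$$
We assume throughout that \emph{$H'/H$ is a rational function with integer
residues and only finitely many $t'_j$ are nonzero}. Rationality is the
condition under which the kernel of the Schur measure is shown to be integrable
in \cite{O}. No positivity or smallness is assumed.

There are two basic examples. If $t'=0$ and $H=\prod(1-a_iz)^{-1}$, then
\eqref{G} is the skew Schur function $s_{\la/\mu}$ of arbitrary complex numbers
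$a_1,\dots,a_d$, each repeated $N$ times. This is the partition function of
lozenge tilings of a strip with complex weights and arbitrary boundary conditions.
If $t'=-\bar t$, then $\GG_N$ is proportional to the evolution, for real time $N$,
of lattice fermions with an arbitrary translation invariant hopping of finite range.

\subsection{Growth of the matrix elements}

Let the diagrams $\la$ and $\mu$, scaled by $N$ in both directions, approach
shapes $\om$ and $\eta$. We prove, see Theorem \ref{t1}, that
\begin{equation}\label{main}
\max_{\la\approx\om,\ \mu\approx\eta}|G_N(\la,\mu)|^2
=\exp\big(N^2\,\FF(\om,\eta)+o(N^2)\big)\,,
\end{equation}
and that $\FF$ is a concave function of the pair $(\om,\eta)$. The maximum over
nearby diagrams cannot be omitted, because individual matrix elements may
vanish. It is, however, exactly what large deviations require. In particular,
we obtain the large deviations of the whole density profile of free fermions
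evolving in real time from any finite number of domain walls, see Corollary \ref{c1}.

\subsection{The variational formula}

The function $\FF$ is a Legendre transform. The dual function, see Theorem
\ref{t2}, is the minimal Dirichlet energy of a map from the exterior of the
unit disk to the cone over the Tits building of $GL(k,\C)$. The behavior of the
map at infinity and at the singularities of $g$ is prescribed, and the dual
variables enter through its boundary values.

\subsection{Connections and earlier work}

\subsubsection{Positive parameters}

The prototype of \eqref{main} is the hook integral of Logan and Shepp \cite{LS}
and Vershik and Kerov \cite{VK}, which is the case $t=(1,0,0,\dots)$, $\mu=\emptyset$.
See \cite{CMR} for much finer asymptotics of multiplicative averages in that
case. For positive weights and two shapes one has the variational principles for
tilings \cite{CKP} and skew tableaux \cite{MPT}. Their counterpart for the
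Itzykson--Zuber integral is due to Matytsin \cite{Ma} and to Guionnet and Zeitouni
\cite{GZ}. These results rest on a product formula or on positivity.
Log-concavity in the partition was advocated in \cite{O2}, and for skew Schur
functions of positive variables it follows from \cite{LPP}. Theorem \ref{t1}
shows that asymptotically it does not need positivity.

\subsubsection{Complex parameters}

The Schur measure of \cite{O} with complex conjugate parameters is proportional to
$|G_N(\la,\emptyset)|^2$. Its limit shapes and edge fluctuations are studied
in \cite{BBW,KZ}. For one domain wall and nearest neighbor hopping, large
deviations of the current were found in \cite{MNS}. The Itzykson--Zuber
integral at small complex coupling is the subject of \cite{N}, and Zelditch
\cite{Z} showed that the formulas for positive arguments can fail for characters
at unitary arguments.

\subsubsection{Harmonic maps}

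The idea that a linear differential equation with a large parameter produces a
harmonic map to the asymptotic cone of a symmetric space is due to Katzarkov,
Noll, Pandit, and Simpson \cite{KNPS}. The functional \eqref{act} below is the
Donaldson functional \cite{D}, or the noncompact WZW action \cite{Ga}, in
triangular coordinates. Gluing maps along geodesics is a technique of Korevaar and
Schoen \cite{KS}. We add an exact identity between this functional and a sum over
pairs of partitions, and an a priori bound for the differential equation, whose
coefficients are not known explicitly.

\section{Statement of the results}

\subsection{Partitions and shapes}

\subsubsection{Conventions}

We shift the coordinates of \cite{O} by $\frac12$ and encode $\la$ by the set
$S(\la)=\{\la_i-i\}\subset\Z$. The set $S(\la)+q$ has charge $q$. The operator
$\GG_N$ preserves charge and commutes with translations. So for
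$S=S(\la)+q$ and $\tS=S(\mu)+q$ its matrix element $G_N(S,\tS)$ equals $G_N(\la,\mu)$.

We identify the site $x$ with the monomial $z^x$, write $f_x$ for the Laurent
coefficients of $f$, and denote by $\cH_-$ the closed span of $\{z^x\}_{x<0}$ in $L^2$
of the unit circle. On the fermions, $\GG_N$ acts as multiplication by $g^N$:
\begin{equation}\label{comm}
\GG_N\psi_x=\sum_y(g^N)_{y-x}\,\psi_y\GG_N\,,\qquad
\GG_N\psi^*_x=\sum_y(g^{-N})_{x-y}\,\psi^*_y\GG_N\,.
\end{equation}

Replacing $g$ by $g_r(z)=g(rz)$ multiplies $G_N(\la,\mu)$ by $r^{|\la|-|\mu|}$. Call $g$
\emph{normalized} if the radius of convergence of $\sum t_jz^j$ exceeds $1$. Thus $g_r$ is
normalized for small $r>0$. The letter $C$ denotes constants independent of $N$.

If $R$ is less than this radius of convergence and $|\mu|=O(N^2)$, then
\begin{equation}\label{apr}
|G_N(\la,\mu)|\le e^{CN^2}R^{-|\la|}\,.
\end{equation}
This follows from the identity \cite[I.5, Example 28]{M}
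$$
\sum_{\la,\nu}q^{|\nu|}\,|s_{\la/\nu}(\tau)|^2=
\prod_{j\ge1}\frac1{1-q^j}\,\exp\frac{j|\tau_j|^2}{1-q^j}\,,
$$
applied with $q=\frac12$ to $\tau_j=NR^jt_j$ and to $\tau_j=Nt'_j$.

\subsubsection{Shapes}

Let $\om_\la$ be the piecewise linear function for which $N\om_\la(x/N)$ is the
number of squares of $\la$ with content $x\in\Z$. A \emph{shape} is a compactly
supported $1$-Lipschitz function which is nondecreasing on $\R_{\le0}$ and
nonincreasing on $\R_{\ge0}$. We write $\la_N\to\om$ if $\om_{\la_N}\to\om$ in $L^1(\R)$. This is
equivalent to uniform convergence together with $|\la_N|/N^2\to\int\om$.

\subsubsection{The generating function}

Fix an integer $A\ge0$ and put $n=AN$. Call $[-n,n)\cap\Z$ the \emph{window}, and call
$\tS$ \emph{confined} if $\Z_{<-n}\subset\tS\subset\Z_{<n}$. Introduce the densities
$$
\rho_S(x)=\one_{\lfloor Nx\rfloor\in S}-\one_{x<A}\,,\qquad
\rho_\om(x)=-\om'(x)-\one_{0\le x<A}\,.
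$$
They agree when $S=S(\la)$ and $\om=\om_\la$. For normalized $g$ and bounded real
functions $V$ on $\R$ and $\tV$ on $[-A,A]$, define
\begin{equation}\label{Z}
Z_N(g;V,\tV)=\sum_{S,\ \tS\text{ confined}}|G_N(S,\tS)|^2\,
\exp\Big(N^2\!\int\big(V\rho_S-\tV\rho_{\tS}\big)\,dx\Big)\,.
\end{equation}
The term $S=\tS=\Z_{<n}$ equals $1$. In every term, $S$ differs from $\Z_{<n}$ in at
most $CN+2|\la|^{1/2}$ places. Hence \eqref{apr} with $R>1$ gives
\begin{equation}\label{Zb}
1\le Z_N\le e^{CN^2}\,,
\end{equation}
uniformly when $V$ and $\tV$ are uniformly bounded. Since $N^{-2}\log Z_N$ is convex in
$(V,\tV)$, it is Lipschitz in the supremum norm on bounded sets, uniformly in $N$.

\subsection{The Dirichlet problem}

Choose points $-A=x_0<\dots<x_m=A$ and set $x_{-1}=-\infty$, $x_{m+1}=\infty$. A pair
$(V,\tV)$ is a \emph{staircase} if it takes constant values $v_a$ and $\tilde v_a$ on each
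$[x_{a-1},x_a)$, with
$$
v_0<\dots<v_{m+1}\,,\qquad\tilde v_1<\dots<\tilde v_m\,.
$$
Put $k=2m+2$ and form the following vectors in $\R^k$:
$$
\bv=(v_0,\dots,v_{m+1},\tilde v_m,\dots,\tilde v_1)\,,\qquad
\bx=(x_0,\dots,x_m,x_m,\dots,x_0)\,.
$$

Let $X$ be the cone over the Tits building of $GL(k,\C)$. Its points $[B,b]$, where
$B\in GL(k,\C)$ and $b\in\R^k$, are the asymptotic classes of the rays
$s\mapsto B^*e^{s\diag b}B$ in the space of positive definite matrices. We identify
$[1,b]$ with $b$. The facts about $X$ that we need are collected in the Appendix.

Let $g$ be normalized. Let $\Omega$ be the set $\{|z|\ge1\}$ with the poles of $g'/g$
removed. These poles and $\infty$ are the \emph{punctures}. From now on $B$ is the lower
triangular matrix given by $(B\xi)_i=\xi_i-\xi_{i-1}$, with $\xi_0=0$. Define
\begin{alignat*}{2}
p(z)&=\Big[B,\ \big(\bv_i-2\cdot\one_{i\ge m+3}\log|g(z)|\big)_i\Big]\,,&\qquad&|z|=1\,,\\
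u_0(z)&=\big(-2\,\bx_i\log|z|-2\cdot\one_{i\ge m+2}\log|g(z)|\big)_i\,,&&z\in\Omega\,.
\end{alignat*}
A locally Lipschitz map $u:\Omega\to X$ is \emph{admissible} if $u=p$ on the circle and
$u=u_0$ near the punctures. Set
$$
E(u)=\int_\Omega\big(|\nabla u|^2-|\nabla u_0|^2\big)\,,\qquad
\cE=\inf_{u\text{ admissible}}E(u)\,,
$$
and
\begin{equation}\label{Lam}
\Lambda(g;V,\tV)=\frac{\cE}{8\pi}-\bv\cdot\bx+
\sum_{j\ge1}j\Big(|t'_j|^2-\tfrac12\,\big|t_j+\overline{t'_j}\big|^2\Big)\,.
\end{equation}

\subsection{Main theorems}

\begin{Theorem}\label{t1}
Let $\om$ and $\eta$ be shapes supported in $[-A,A]$, with $A\ge1$, and let
\begin{equation}\label{F}
\FF(\om,\eta)=\inf\Big(\Lambda(g_r;V,\tV)-\int\big(V\rho_\om-\tV\rho_\eta\big)
-2\log r\int(\om-\eta)\Big)\,,
\end{equation}
where the infimum is over all staircases and all $r>0$ such that $g_r$ is normalized.
If $\la_N\to\om$ and $\mu_N\to\eta$, then
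$$
\limsup_{N\to\infty}N^{-2}\log|G_N(\la_N,\mu_N)|^2\le\FF(\om,\eta)\,,
$$
and for some such sequences the limit exists and equals $\FF(\om,\eta)$. The function
$\FF$, with values in $[-\infty,\infty)$, does not depend on $A$ and is concave.
\end{Theorem}

\begin{Theorem}\label{t2}
For every normalized $g$ and every staircase,
$$
\lim_{N\to\infty}N^{-2}\log Z_N(g;V,\tV)=\Lambda(g;V,\tV)\,.
$$
\end{Theorem}

\subsection{Strategy of proof}

In Section \ref{s3} we express $Z_N$ exactly through the factorization of a positive
definite $k\times k$ loop. Positivity of the loop comes from the monotonicity of $V$ and
$\tV$. In Section \ref{s4} we show that the factorization converges to an energy
minimizing map, which proves Theorem \ref{t2}. Monotonicity is no real restriction,
because the scaling $g\mapsto g_r$ adds a linear function to both potentials. Using
this, we deduce Theorem \ref{t1} in Section \ref{s5}.

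\section{An exact formula for the generating function}\label{s3}

\subsection{The determinantal process}

Let $w(x)=\exp\big(N^2\int_{x/N}^{(x+1)/N}V\big)$ for $x\in\Z$, and define $\tw(x)$ on the
window in the same way. The terms of \eqref{Z}, divided by $Z_N$, form a probability
measure. We encode $(S,\tS)$ by the set $S$ in one copy of $\Z$ together with the
complement of $\tS$ in a copy of the window. The following statement extends the
determinantal formula of \cite{O}.

\begin{Proposition}\label{p1}
This random set is determinantal. Its kernel is the orthogonal projection onto
\begin{equation}\label{graph}
\Big\{\big(w^{1/2}\,(g^Nf),\ \tw^{1/2}f|_{\textup{window}}\big)\ :\ f\in z^n\cH_-\Big\}\,,
\end{equation}
where the weights multiply the Laurent coefficients.
\end{Proposition}

\proof The function $g/H$ and its inverse preserve every space $z^y\cH_-$. So,
before the weights are applied, \eqref{graph} is the closed span of the vectors
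$$
(H^Nz^x,\,0)\,,\quad x<-n\,,\qquad
\big(H^N\,[(g/H)^Nz^x]_{\ge-n},\ z^x\big)\,,\quad-n\le x<n\,,
$$
where the bracket discards the powers below $-n$. Keep only the vectors with
$x\ge-M$, where $M>n$. They vanish at the sites below $-M$. By the Jacobi--Trudi formula, their
maximal minors are $\pm G_N(S,\tS)$, with $S\supset\Z_{<-M}$. By the Cauchy--Binet
formula, the measure conditioned on $S\supset\Z_{<-M}$ is determinantal, and its kernel
is the projection onto the span of the weighted vectors. As $M\to\infty$, both
the measures and the projections converge. \qed

We denote the diagonal values of this kernel on the two copies by $K(x)$ and
$\tilde K(x)$. Then
\begin{equation}\label{dZ}
d\log Z_N=\sum_{x\in\Z}\big(K(x)-\one_{x<n}\big)\,d\log w(x)
+\sum_{-n\le x<n}\tilde K(x)\,d\log\tw(x)\,.
\end{equation}

\subsection{A triangular loop}

\subsubsection{Conductances}

Let $(V,\tV)$ be a staircase and $n_a=\lfloor Nx_a\rfloor$. Moving the steps to the points
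$n_a/N$ changes $Z_N$ by a factor $e^{O(N)}$. So we may assume that $w=w_a=e^{Nv_a}$ and
$\tw=\tw_a=e^{N\tilde v_a}$ on $[n_{a-1},n_a)$. Because the weights increase, there are
positive numbers $\ka_b$ and $\tk_b$ such that
\begin{equation}\label{cond}
\frac1{w_a}=\sum_{b=a}^{m+1}\frac1{\ka_b}\,,\qquad
\frac1{\tw_a}=\sum_{b=a}^{m}\frac1{\tk_b}\,.
\end{equation}
They satisfy $\ka_a/w_a\to1$ and $\tk_a/\tw_a\to1$ as $N\to\infty$.

In the rest of this section $N$ is fixed, $\ka_b$ and $\tk_b$ are arbitrary positive
variables, and the weights are defined by \eqref{cond}. Set
\begin{align*}
\ka&=\diag(\ka_0,\dots,\ka_{m+1},\tk_m,\dots,\tk_1)\,,\\
D&=\diag(z^{n_0},\dots,z^{n_m},\,z^{n_m}g^N,\dots,z^{n_0}g^N)\,,\\
J&=\diag(1,\dots,1,\,g^{-N},\dots,g^{-N})\,,\qquad L=\ka^{1/2}JBD\,,
\end{align*}
where $J$ begins with $m+2$ ones. The loop $L$ is lower triangular. The subspace
$L\cH_-^k$ consists of the vectors with components
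\begin{equation}\label{edges}
\ka_b^{1/2}(f_b-f_{b-1})\,,\ \ 0\le b\le m+1\,,\qquad
\tk_b^{1/2}(\tilde f_{b-1}-\tilde f_b)\,,\ \ 1\le b\le m\,.
\end{equation}
Here $f_a,\tilde f_a\in z^{n_a}\cH_-$ for $0\le a\le m$, while $f_{-1}=0$ and
$f_{m+1}=g^N\tilde f_m$.

\subsubsection{Charges}

Let $\Pi_i(x)$ be the diagonal entry, at component $i$ and site $x$, of the orthogonal
projection onto $L\cH_-^k$. Define the charges
$$
Q_i=\sum_x\big(\Pi_i(x)-\one_{x<0}\big)\,.
$$
We write $Q_b$ and $\tilde Q_b$ for the charges of the two kinds of components in
\eqref{edges}.

The subspace $\tilde f_m=0$ is a direct sum over the sites. Let $n_{a-1}\le x<n_a$. In the
first group of components, the fiber over $x$ consists of the vectors supported on
$b\ge a$ and orthogonal to the unit vector $\big(\sqrt{w_a/\ka_b}\,\big)_{b\ge a}$. In the
second group, the fiber has the same description for $x$ in the window. It is
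everything for $x<-n$ and zero for $x\ge n$.

Now project a vector with $\tilde f_m=f$ onto the orthogonal complement of this
subspace. Its coordinates along the two unit vectors are $w(x)^{1/2}(g^Nf)_x$ and
$-\tw(x)^{1/2}f_x$. So the complement in $L\cH_-^k$ is a copy of \eqref{graph}, and
\begin{align*}
\Pi_b(x)&=\one_{x<n_b}\Big(1-\frac{w(x)}{\ka_b}\big(1-K(x)\big)\Big)\,,\\
\tilde\Pi_b(x)&=\one_{x<n_b}-\one_{-n\le x<n_b}\,\frac{\tw(x)}{\tk_b}\big(1-\tilde K(x)\big)\,.
\end{align*}
By \eqref{cond}, $\pa\log w(x)/\pa\log\ka_b=\one_{x<n_b}\,w(x)/\ka_b$, and similarly for $\tw$.
Comparing with \eqref{dZ}, we obtain
\begin{equation}\label{Q1}
Q_b=\min(n_b,n)+\frac{\pa\log Z_N}{\pa\log\ka_b}\,,\qquad
\tilde Q_b=n_b+\frac{\pa}{\pa\log\tk_b}\log\frac{Z_N}{\prod_x\tw(x)}\,.
\end{equation}

\subsection{The action}

\subsubsection{Factorization}

Let $\cD=\{|z|\ge1\}\cup\{\infty\}$. We have a factorization
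$$
L=\Theta\,Y\,,
$$
where $\Theta$ is unitary on the circle and $Y$, $Y^{-1}$ are holomorphic in a
neighborhood of $\cD$. It is unique up to a constant unitary matrix and depends
smoothly on $L$, see \cite[Theorem 8.1.1]{PS}.

Write $Y^*Y=T^*T$, where $T$ is lower triangular with positive diagonal entries
$e^{\phi_i/2}$. On the circle, $T$ differs from $L$ by a diagonal unitary factor on the left
which does not depend on $\ka$. In particular,
\begin{equation}\label{bdry}
\phi_i=\log\ka_{ii}+2N\,\one_{i=m+2}\log|g|\,,\qquad|z|=1\,.
\end{equation}

Since $L\cH_-^k=\Theta\cH_-^k$, the number $\Pi_i(x)$ is the sum over $j>x$ of the squared
norms of the $i$th rows of the coefficients $\Theta_j$. Therefore $Q_i$ is the mean over the circle of
the $i$th diagonal entry of
$$
z\Theta'\Theta^{-1}=zL'L^{-1}-L\,(zY^{-1}Y')\,L^{-1}\,.
$$
We have $Y^{-1}Y'=(T^*T)^{-1}\pa(T^*T)$, so the diagonal of $TY^{-1}Y'T^{-1}$ is $\pa\phi$. This gives
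\begin{equation}\label{Q2}
Q_i=\lfloor N\bx_i\rfloor+\frac1{4\pi}\int_{|z|=1}\pa_\nu\phi_i\,|dz|\,,
\end{equation}
where $\nu$ is the outward normal of $\cD$.

\subsubsection{Variation of the action}

Put $\mathsf a=(\bp T)\,T^{-1}$. This matrix is lower triangular, with diagonal part
$\mathsf a_0=\frac12\bp\phi$. The matrix $W=YT^{-1}$ is unitary and $\bp Y=0$, so
$W^{-1}\bp W=-\mathsf a$ and $W^{-1}\pa W=\mathsf a^*$. The compatibility condition is
\begin{equation}\label{flat}
\pa\mathsf a+\bp\mathsf a^*=[\mathsf a,\mathsf a^*]\,.
\end{equation}
Using the Hilbert--Schmidt norm, define
\begin{equation}\label{act}
\cA=\frac1\pi\int_\cD\big(\|\mathsf a\|^2+\|\mathsf a_0\|^2\big)
=\frac1{8\pi}\int_\cD|\nabla\phi|^2+\frac1\pi\int_\cD\|\mathsf a-\mathsf a_0\|^2\,.
\end{equation}

Vary $\ka$ and write $\delta T=\ep T$. Then $\ep$ is lower triangular, its diagonal part is
$\ep_0=\frac12\delta\phi$, and $\delta\mathsf a=\bp\ep+[\ep,\mathsf a]$. By \eqref{flat},
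\begin{align*}
\delta\|\mathsf a\|^2&=2\re\big(\bp\tr\mathsf a^*\ep+\tr\ep\,\pa\mathsf a\big)\,,\\
\delta\|\mathsf a_0\|^2&=2\re\big(\bp\tr\mathsf a_0^*\ep_0-\tr\ep_0\,\pa\mathsf a_0\big)\,.
\end{align*}
The last terms cancel because the matrices are triangular. On the circle,
$\ep=\ep_0=\frac12\delta\log\ka$. So Stokes' theorem and \eqref{Q2} give
$$
\delta\cA=\frac1{4\pi}\int_{|z|=1}\delta\phi\cdot\pa_\nu\phi\,|dz|
=\sum_i\big(Q_i-\lfloor N\bx_i\rfloor\big)\,\delta\log\ka_{ii}\,.
$$
This leads to the following

\begin{Proposition}\label{p2} We have
$$
\log Z_N=\cA+\sum_{b=1}^m(n_b-n_{b-1})\log\frac{\tw_b}{\tk_b}
+N^2\sum_{j\ge1}j\Big(|t_j|^2-\tfrac12\,\big|t_j+\overline{t'_j}\big|^2\Big)\,.
$$
\end{Proposition}

\proof The entry of $\bx$ which corresponds to $\tk_b$ is $x_{b-1}$. Hence, by
\eqref{Q1}, the two sides have the same derivatives in $\ka$. To compare the constants, let
all ratios $\ka_{i+1,i+1}/\ka_{ii}$ tend to $0$. Then $w_a/w_b\to1$, $\tw_a/w_b\to0$, and
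$\tw_b/\tk_b\to1$. Only the terms with $\tS=\Z_{<n}$ survive in \eqref{Z}, and
$$
Z_N\to\sum_\la|s_\la(Nt)|^2=\exp\Big(N^2\sum j|t_j|^2\Big)\,.
$$
The loop $L\ka^{-1/2}$ has the same action as $L$ and tends to a diagonal loop. So $8\pi\cA$
tends to the Dirichlet integral of the bounded harmonic extension of $2N\log|g|$,
which is $4\pi N^2\sum j|t_j+\overline{t'_j}|^2$. \qed

\section{Convergence to a harmonic map}\label{s4}

\subsection{The a priori bound}

We return to the weights of a fixed staircase. The matrix
$$
\Psi=YD^{-1}=\Theta^{-1}\ka^{1/2}JB
$$
is holomorphic and invertible on $\Omega$. It is single-valued because the residues of
$H'/H$ are integers.

\begin{Proposition}\label{p3}
We have $\|Y^{\pm1}\|\le e^{CN}$ on $\cD$, and $\|\Psi'\Psi^{-1}\|\le CN$ on every compact subset
of $\Omega$.
\end{Proposition}

\proof On the circle $\|Y^{\pm1}\|=\|L^{\pm1}\|\le e^{CN}$, so the first claim follows from the
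maximum principle. It implies $\|\Theta^{\pm1}\|\le e^{CN}$ in a fixed annulus
$1\le|z|\le1+\ep$, and hence in the reflected annulus, since
$\Theta(1/\bar z)^*=\Theta(z)^{-1}$. As $\Theta$ is unitary on the circle, the three circles theorem
shows that it is bounded within distance $1/N$ of the circle. By Cauchy's estimate,
$\|\Theta'\|\le CN$ on the circle. Therefore
$$
\Psi'\Psi^{-1}=-\Theta^{-1}\Theta'+\Theta^{-1}J'J^{-1}\Theta
$$
is $O(N)$ there.

On the other hand, $z\Psi'\Psi^{-1}=zY'Y^{-1}-Y(zD'D^{-1})Y^{-1}$ is meromorphic on $\cD$, with
poles no worse than those of $zg'/g$. Multiply it by a fixed rational function, holomorphic
on $\cD$, which cancels these poles and has no other zeros in $\cD$. The maximum
principle gives the second claim. \qed

\subsection{The limit map}

\subsubsection{Definition}

Fix a nonprincipal ultrafilter on the set of $N$'s. Until the end of Section \ref{s4},
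limits in $N$ are taken along it. Let $\hX\supset X$ be the corresponding asymptotic cone,
and let $\varpi:\hX\to\R^k$ be the retraction defined in the Appendix.

By Proposition \ref{p3}, the positive matrices $h_N=\Psi^*\Psi$ define a locally Lipschitz map
$$
U:\Omega\to\hX\,.
$$
On the circle $h_N=B^*J^*\ka JB$, so $U=p$ there. The bound on $Y^{\pm1}$ shows that
$d(U,u_0)$ is bounded on $\Omega$. Finally, $\lim\phi/N=\varpi U-u_0$.

\subsubsection{Limit of the action}

Let $\Phi_j=N^{-1}\sum_{i>j}\phi_i$. The diagonal part of \eqref{flat} gives
$$
N\Delta\Phi_j=4\sum_{l\le j<i}|\mathsf a_{il}|^2\ge0\,.
$$
By Proposition \ref{p3}, the functions $\Phi_j$ are uniformly bounded on $\cD$ and uniformly
Lipschitz on compact subsets of $\Omega$. In particular, their fluxes through the circle
are bounded, so the measures $\Delta\Phi_j$ have bounded mass. It follows that the last term
in \eqref{act} is $O(N)$.

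By Jensen's formula, the mass of $\Delta\Phi_j$ within distance $\ep$ of a puncture is
$O(1/|\log\ep|)$, uniformly in $N$. Away from the punctures, $\Phi_j$ converges uniformly. Let
$f$ be the difference of the functions $\Phi_j$ for two values of $N$. By \eqref{bdry}, $f$
equals a small constant $c$ on the circle, and $\int|\nabla f|^2=-\int(f-c)\Delta f$. So the
gradients converge in $L^2(\cD)$, and
\begin{equation}\label{limA}
\lim N^{-2}\cA=\frac1{8\pi}\int_\Omega|\nabla(\varpi U-u_0)|^2\,.
\end{equation}

\subsection{Local structure of the limit map}

\subsubsection{Parallel transport}

The holomorphic matrices $N^{-1}\Psi'\Psi^{-1}$ converge locally uniformly in the interior
of $\Omega$. Let $\alpha_1(z),\dots,\alpha_k(z)$ be the eigenvalues of the limit. Fix an interior
point $z$, a complex number $e$ with $|e|=1$, and real numbers $a<b$. We claim that the
singular values $s_j$ of $\Psi(z+b\delta e)\,\Psi(z+a\delta e)^{-1}$ satisfy, up to order,
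\begin{equation}\label{wkb}
\lim N^{-1}\log s_j=(b-a)\,\delta\,\re(\alpha_je)+o(\delta)\,,\qquad\delta\to+0\,.
\end{equation}

It suffices to find the norm of the transport on each exterior power of $\C^k$. There
the equation along the segment has the form $\dot y=NM(s)y$. Let $\beta$ be the largest
real part of an eigenvalue of the limit of $M$ at $z$. Given $\ep>0$, choose a basis in
which this limit is within $\ep/2$ of the diagonal matrix of its eigenvalues. For small
$\delta$, and $N$ in a set of the ultrafilter, $M(s)$ is then within $\ep$ of that diagonal matrix.
So $|y|^2$ grows at rate at most $2N(\beta+\ep)$.

Let $P$ be the coordinate projection corresponding to the eigenvalues with real part $\beta$, and let
$I=|Py|^2-|(1-P)y|^2$. If the other real parts are below $\beta-2\ep$, then
$\dot I\ge2N(\beta-\ep)I$. This gives the matching lower bound and proves \eqref{wkb}.

In particular,
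\begin{equation}\label{dens}
|\nabla U|^2=4\sum_j|\alpha_j|^2\,,
\end{equation}
which is a continuous function.

\subsubsection{Subharmonicity}

\begin{Proposition}\label{p4}
For every $q\in\hX$ we have $\Delta\,d(U,q)^2\ge2|\nabla U|^2$ as distributions. Also,
$|\nabla\varpi U|=|\nabla U|$ almost everywhere.
\end{Proposition}

\proof Let $q$ be represented by matrices $q_N$. Let $\sigma_1\ge\dots\ge\sigma_k$ be the limits of
$N^{-1}$ times the logarithms of the eigenvalues of $q_N^{-1}h_N(z)$. These functions are
locally Lipschitz, and $d(U,q)^2=\sum\sigma_j^2$. The partial sums
$$
\Sigma_j=\sigma_1+\dots+\sigma_j=\lim\frac2N\log\big\|\wedge^j(\Psi q_N^{-1/2})\big\|
$$
are subharmonic, and $\Sigma_k$ is harmonic. Therefore
$$
\Delta\,d(U,q)^2=2|\nabla\sigma|^2+2\sum_{j<k}(\sigma_j-\sigma_{j+1})\,\Delta\Sigma_j\ge2|\nabla\sigma|^2\,.
$$
It remains to show that $|\nabla\sigma|=|\nabla U|$ at every point $z$ where $\sigma$ is differentiable.

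Write $h_N(z\pm\delta e)=F^*e^{\pm N\diag l}F$, where $F$ and $l\in\R^k$ depend on $N$ and $\delta$. By
\eqref{wkb}, the limits of the $l_j$ are $2\delta\re(\alpha_je)+o(\delta)$, in some order. By
\eqref{wkb} again, each of the distances from $U(z)$ to $U(z\pm\delta e)$ is half the distance
between these two points, up to $o(\delta)$. Since $\hX$ is CAT(0), $U(z)$ is within $o(\delta)$ of their
midpoint, which is represented by $F^*F$.

Order the rows of $M=Fq_N^{-1/2}$ greedily, taking at each step the row farthest from the
span of the preceding ones, and reorder $l$ accordingly. Let $r_j$ be the $j$th of these
distances. Then $M$ is within $\sqrt k\,r_j$ of a matrix of rank $j-1$, so its $j$th
singular value is at most $\sqrt k\,r_j$. Hence the wedge product of the first $j$ rows,
whose norm is $r_1\cdots r_j$, has norm at least $k^{-j/2}\|\wedge^jM\|$. Multiplying
the rows by $e^{\pm Nl_i/2}$, we conclude that
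$$
\Sigma_j(z\pm\delta e)\ge\Sigma_j(z)\pm\lim(l_1+\dots+l_j)-o(\delta)\,.
$$
Since $\Sigma_j$ is differentiable at $z$, these two inequalities force
$\delta\,\pa_e\sigma_j=\lim l_j+o(\delta)$. So $\sum(\pa_e\sigma_j)^2=4\sum(\re\alpha_je)^2$, and
$|\nabla\sigma|=|\nabla U|$ by \eqref{dens}.

For the second claim take $q_N=\diag(e^{-cN},e^{-2cN},\dots,e^{-kcN})$. On a given compact set
$\|\Psi^{\pm1}\|\le e^{CN}$. So for large $c$ the norm of $\wedge^j(\Psi q_N^{-1/2})$ is comparable to that
of the wedge product of the last $j$ columns. Then $\sigma$ is $\varpi U$ in reverse order, plus
a constant. \qed

\subsection{The limit map minimizes energy}

\subsubsection{Compactly supported variations}

\begin{Proposition}\label{p5}
Let $u:\Omega\to\hX$ be locally Lipschitz, with $u=U$ on the circle and near the punctures.
Then $\int_\Omega\big(|\nabla u|^2-|\nabla U|^2\big)\ge0$.
\end{Proposition}

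\proof We may assume that $u=U$ near the circle. Indeed, $d(u,U)=O(|z|-1)$. So
geodesic interpolation from $U$ to $u$ across the collar $\ep\le|z|-1\le2\ep$ has a Lipschitz
constant independent of $\ep$, and it changes the integral by $O(\ep)$.

Define
$$
R(z,\zeta)=d\big(U(z),u(\zeta)\big)^2-d\big(U(\zeta),u(\zeta)\big)^2-d\big(U(z),U(\zeta)\big)^2\,.
$$
This vanishes unless $\zeta$ lies in a fixed compact subset of the interior of $\Omega$. By \eqref{quad},
$$
R(z,\zeta)+R(\zeta,z)\le d\big(u(z),u(\zeta)\big)^2-d\big(U(z),U(\zeta)\big)^2\,.
$$
Average over the circle $|z-\zeta|=\ep$, integrate in $\zeta$, and divide by $\ep^2$. As $\ep\to0$, the right
side tends to $\frac12\int(|\nabla u|^2-|\nabla U|^2)$. The two terms on the left contribute equally.

By Proposition \ref{p4} with $q=u(\zeta)$, the average of the first two terms of $R$ is at
least $\frac12\ep^2\big(|\nabla U(\zeta)|^2-o(1)\big)$, uniformly in $\zeta$. The average of
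$\ep^{-2}d(U(z),U(\zeta))^2$ converges boundedly to $\frac12|\nabla U(\zeta)|^2$. So the lower limit of the
left side is nonnegative. \qed

\subsubsection{Gluing at the punctures}

Since $\hX$ has a $1$-Lipschitz retraction onto $X$, the value $\cE$ does not change if
admissible maps are allowed to take values in $\hX$.

Suppose that $f:\Omega\to\R^k$ is locally Lipschitz, vanishes near the punctures, and equals
$\varpi p-u_0$ on the circle. Since $u_0$ is harmonic, Green's formula gives
\begin{equation}\label{ell}
2\int_\Omega\nabla u_0\cdot\nabla f=\ell\,,\qquad
\ell=8\pi\Big(\bv\cdot\bx+\sum_jj\big(|t_j|^2-|t'_j|^2\big)\Big)\,.
\end{equation}

\begin{Proposition}\label{p6} We have
$\cE=\ell+\int_\Omega|\nabla(\varpi U-u_0)|^2$.
\end{Proposition}

\proof Denote the right side by $\cE'$. Choose smooth functions $\chi:\Omega\to[0,1]$ which equal
$1$ near the punctures, vanish on an exhausting sequence of compact sets, and satisfy
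$\int|\Delta\chi|\to0$. In a local coordinate $\zeta$ at a puncture, one can take a fixed function
of $\log|\zeta|/M$ and let $M\to\infty$.

Let $U_\chi$ be the point at fraction $\chi$ of the geodesic from $U$ to $u_0$. The map $U_\chi$ is
admissible, while $U_{1-\chi}=U$ near the punctures. Put
$$
R_\chi=\int_\Omega\big(|\nabla U|^2-|\nabla U_{1-\chi}|^2\big)\,.
$$
By \eqref{glue},
$$
|\nabla U_\chi|^2+|\nabla U_{1-\chi}|^2\le|\nabla U|^2+|\nabla u_0|^2
-\nabla\chi\cdot\nabla\big((1-2\chi)\,d(U,u_0)^2\big)\,.
$$
We integrate the last term by parts. Since $d(U,u_0)$ is bounded, this gives
$E(U_\chi)\le R_\chi+o(1)$. On the other hand, $\varpi$ is $1$-Lipschitz, so \eqref{ell} gives
$E(U_\chi)\ge\ell+\int|\nabla(\varpi U_\chi-u_0)|^2\ge\cE'-o(1)$. Thus
\begin{equation}\label{chain}
\cE'-o(1)\le E(U_\chi)\le R_\chi+o(1)\,.
\end{equation}

By Proposition \ref{p4}, the integrand of $R_\chi$ is at most
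$$
|\nabla\varpi U|^2-|\nabla\varpi U_{1-\chi}|^2\le|\nabla(\varpi U-u_0)|^2
+2\nabla u_0\cdot\nabla(\varpi U-\varpi U_{1-\chi})\,.
$$
So $R_\chi\le\cE'$ by \eqref{ell}, and \eqref{chain} gives $\cE\le\cE'$.

Conversely, let $u$ be admissible, and take $\chi$ so far along the sequence that $u=u_0$
near its support. Let $u'$ equal $U_{1-\chi}$ on this support and $u$ elsewhere. Then
$|\nabla u'|^2=|\nabla u|^2+|\nabla U_{1-\chi}|^2-|\nabla u_0|^2$. Proposition \ref{p5}, applied to $u'$,
says that $R_\chi\le E(u)$. Now \eqref{chain} gives $\cE'\le E(u)$. \qed

Proposition \ref{p2}, \eqref{limA}, and Proposition \ref{p6} show that $N^{-2}\log Z_N$
tends to \eqref{Lam} along the ultrafilter. This value does not depend on the
ultrafilter, so Theorem \ref{t2} is proved.

\section{Asymptotics of the matrix elements}\label{s5}

\subsection{The upper bound}

We first show that moving a few particles in $\mu$ can be compensated by a change of $\la$.

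\begin{Proposition}\label{p7}
Suppose that, along a sequence of $N$'s, $\la\to\om$, $\mu\to\eta$, and
$|G_N(\la,\mu)|\ge e^{-CN^2}$. Suppose that $\mu^\circ\to\eta$ and that $S(\mu^\circ)$ differs from $S(\mu)$
in $o(N)$ places. Then there exist $\la^\circ\to\om$ such that
$$
|G_N(\la^\circ,\mu^\circ)|\ge e^{-o(N^2)}\,|G_N(\la,\mu)|\,.
$$
\end{Proposition}

\proof The vector $v_\mu$ is obtained from $v_{\mu^\circ}$ by $j=o(N)$ fermionic operators.
Commute them through $\GG_N$ by \eqref{comm}, with $g$ replaced by a normalized $g_r$, $r<1$. The
coefficients of $g_r^{\pm N}$ have absolute sum at most $e^{C_rN}$. Hence
$$
r^{|\la|-|\mu|}\,|G_N(\la,\mu)|\le e^{jC_rN}\,r^{|\la^\circ|-|\mu^\circ|}\,|G_N(\la^\circ,\mu^\circ)|
$$
for some $\la^\circ$ such that $S(\la^\circ)$ differs from $S(\la)$ in at most $j$ places. Any such
$\la^\circ$ satisfies $|\om_{\la^\circ}-\om_\la|\le j/N$, and therefore $|\la^\circ|\ge|\la|-o(N^2)$.

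Let $r\to0$ slowly as $N\to\infty$. With $e_N=\max(|\la^\circ|-|\la|,0)$ we get
$$
|G_N(\la,\mu)|\le e^{o(N^2)}\,r^{e_N}\,|G_N(\la^\circ,\mu^\circ)|\,.
$$
This implies the stated inequality. Together with \eqref{apr}, it also gives
$(R/r)^{e_N}\le e^{CN^2}$. So $e_N=o(N^2)$ and $\la^\circ\to\om$. \qed

Now let $\la_N\to\om$ and $\mu_N\to\eta$. To prove the upper bound in Theorem \ref{t1}, we may
pass to a subsequence on which $|G_N|\ge e^{-CN^2}$. The set $S(\mu_N)$ can be made confined,
keeping its charge, by changing it in $o(N)$ places. So by Proposition \ref{p7} we may
assume that it is confined. The corresponding term of $Z_N(g_r;V,\tV)$ equals
$$
|G_N(\la_N,\mu_N)|^2\exp N^2\Big(2\log r\int(\om-\eta)+\int\big(V\rho_\om-\tV\rho_\eta\big)+o(1)\Big)\,.
$$
It is at most the whole sum, and Theorem \ref{t2} gives the upper bound.

\subsection{The lower bound}

\subsubsection{Tilting}

Assume that $\FF=\FF(\om,\eta)>-\infty$, since otherwise there is nothing more to prove. Fix
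$\delta>0$ and an integer $l$. Let $\hat x$ be the point of $[-A,A]$ nearest to $x$, and define
$$
a(S,\tS)=\Big(\int\hat x^j\rho_S\,,\ \int\hat x^j\rho_{\tS}\Big)_{0\le j<l}\in\R^{2l}\,,\qquad
e(S)=\int(x-\hat x)\,\rho_S\ge0\,.
$$
Let $a_*$ be the value of $a$ for the densities $\rho_\om$ and $\rho_\eta$. For
$\theta=(\theta_j,\tilde\theta_j)\in\R^{2l}$ set
\begin{equation}\label{tilt}
\Lambda_N(\theta)=N^{-2}\log\sum_{S,\ \tS\text{ confined}}|G_N(S,\tS)|^2\,e^{N^2(\theta\cdot a-\beta e(S))}\,.
\end{equation}
The sum is $Z_N(g_r;V,\tV)$ with
$$
r=e^{-\beta/2}\,,\qquad V=\beta\hat x+\sum\theta_j\hat x^j\,,\qquad
\tV=\beta\hat x-\sum\tilde\theta_j\hat x^j\,.
$$

By \eqref{Zb}, there are $\beta_0$ and $C_0>\FF$ such that $\Lambda_N(0)\le C_0$ for $\beta=\beta_0$, and hence
for $\beta\ge\beta_0$. Choose $M$ with $\delta M>C_0-\FF+1$. Then choose $\beta>\beta_0+M$ so large that $V$ and
$\tV$ are nondecreasing whenever $|\theta|\le M$. Such pairs are uniform limits of staircases. So
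Theorem \ref{t2}, the definition \eqref{F}, and the Lipschitz property of $N^{-2}\log Z_N$ give
\begin{equation}\label{low}
\Lambda_N(\theta)-\theta\cdot a_*\ge\FF-o(1)\,,\qquad\text{uniformly for }|\theta|\le M\,.
\end{equation}

It follows that, for large $N$, the minimum of $\Lambda_N(\theta)-\theta\cdot a_*+\delta|\theta|$ over this ball
is attained at an interior point $\theta_N$. The mean of $a$ under the corresponding
probability measure is $a_N=\nabla\Lambda_N(\theta_N)$. It satisfies
\begin{equation}\label{mean}
|a_N-a_*|\le\delta\,,\qquad\theta_N\cdot(a_N-a_*)\le0\,.
\end{equation}

\subsubsection{Concentration}

By Proposition \ref{p1}, this measure is determinantal with a projection kernel. So the
variance of a linear statistic with test function $f$ is at most
$$
2\sup|f|^2\Big(\sum K(1-K)+\sum\tilde K(1-\tilde K)\Big)\,.
$$
The second sum is at most $2n$. The first is at most the expected number of places
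where $S$ differs from $\Z_{<n}$. That number is $O(N)$, by the Lipschitz property of
$N^{-2}\log Z_N$ in the direction $V=\operatorname{sgn}(x-A)$. Hence $a$ has variance $O(1/N)$,
and at least half of the mass lies on $|a-a_N|\le N^{-1/4}$.

Combining this with \eqref{low} and \eqref{mean}, we obtain
$$
\sum_{|a-a_*|\le2\delta}|G_N(S,\tS)|^2\,e^{-\beta N^2e(S)}\ge e^{N^2(\FF-o(1))}\,.
$$
The terms with $e(S)>\delta$ contribute at most $e^{N^2(C_0-\delta M)}$, which is negligible. The
remaining terms have $|\la|=O(N^2)$, so there are only $e^{O(N)}$ of them. Therefore some pair
$(S,\tS)$ satisfies
$$
|a-a_*|\le2\delta\,,\qquad e(S)\le\delta\,,\qquad|G_N(S,\tS)|^2\ge e^{N^2(\FF-o(1))}\,.
$$

Let $\delta\to0$ and $l\to\infty$ slowly with $N$. Since $e(S)\to0$, the set $S$ has $o(N)$ particles to
the right of the window and $o(N)$ holes to the left of it. The moments converge, so $\rho_S\to\rho_\om$ and
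$\rho_{\tS}\to\rho_\eta$ weakly. In particular, the common charge is $o(N)$. For the corresponding
partitions, $\om_\la$ and $\om_\mu$ converge uniformly, and their integrals converge because
$e(S)\to0$. Thus $\la\to\om$ and $\mu\to\eta$, and the upper bound is attained.

This characterizes $\FF$ without reference to $A$. By \eqref{F}, it is an infimum of affine
functions of $(\om,\eta)$, hence concave. Theorem \ref{t1} is proved.

\subsection{Large deviations}

Fix a partition $\mu$, and let $\mu^{(N)}$ be obtained by replacing each square by an $N\times N$ block.
Let $\eta$ be its shape. In the language of fermions, $v_{\mu^{(N)}}$ is a state with finitely many
domain walls. Put $\sigma=\sum j|t_j|^2$. If $t'=-\bar t$, the operator $e^{-N^2\sigma/2}\,\GG_N$ is
unitary, so
\begin{equation}\label{prob}
\operatorname{Prob}_N(\la)=e^{-N^2\sigma}\,\big|G_N(\la,\mu^{(N)})\big|^2
\end{equation}
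is a probability measure. The same holds for any normalized $g$ if $\mu=\emptyset$, and then
\eqref{prob} is the Schur measure with conjugate parameters.

\begin{Corollary}\label{c1}
In both cases, for every shape $\om$,
$$
\lim_{\delta\to0}\ \lim_{N\to\infty}N^{-2}\log\operatorname{Prob}_N\big(\|\om_\la-\om\|_{L^1}<\delta\big)
=\FF(\om,\eta)-\sigma\,,
$$
where the inner limit may be read as either the upper or the lower limit. The rate
function $\sigma-\FF(\,\cdot\,,\eta)$ is convex.
\end{Corollary}

\proof The event contains $e^{O(N)}$ partitions, so only the largest term matters. The upper
bound follows from Theorem \ref{t1} by a diagonal argument. For the lower bound, take
the extremal sequences $\la_N$, $\mu_N$ of Theorem \ref{t1}. The density of particles for $\eta$ takes
only the values $0$ and $1$. So $S(\mu_N)$ differs from $S(\mu^{(N)})$ in $o(N)$ places, and
Proposition \ref{p7} applies. \qed

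\subsection{Remarks}

\subsubsection{Individual matrix elements}

The inequality in Theorem \ref{t1} can be strict. If $g$ is even, then $G_N(\la,\mu)=0$
unless $\la$ and $\mu$ have the same $2$-core, and the shapes do not see this condition.

\subsubsection{Integrality of the residues}

This hypothesis cannot be dropped. Take $H=(1-az)^{-1/2}$ with $0<a<1$, and $\mu=\emptyset$. Then
\eqref{prob} is a $z$-measure, and
$$
s_\la(Nt)=a^{|\la|}\prod_{\square\in\la}\frac{N/2+c(\square)}{h(\square)}\,,
$$
where $c$ and $h$ are the content and the hook length. For even $N$, this vanishes for
all $\la$ close to the $N\times N$ square. For odd $N$, its absolute value at the square is at
least $e^{-CN^2}$. So the limit in Corollary \ref{c1} does not exist.

\subsubsection{The smallest case}

If $A=m=0$, then $Z_N$ is the generating function of the side of the Durfee square under
the Schur measure. Here $k=2$, and $X$ is the product of a line and a bouquet of rays
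indexed by the lines in $\C^2$. The data $u_0$ and $p$ involve only the two coordinate lines and
the line through $(1,1)$. So the nonlinear part of the problem is a harmonic map to a
tripod, that is, an optimal division of $\Omega$ into three phases.

\appendix

\section{Positive matrices and their cones: summary of facts}

The facts below are standard. See \cite{BH} for CAT(0) spaces, Tits boundaries, and
asymptotic cones.

\subsubsection*{The symmetric space}

Let $\cP$ be the space of positive definite Hermitian $k\times k$ matrices. The distance
$\dist(h,h')$ is the Euclidean norm of the vector of logarithms of the eigenvalues of
$h^{-1}h'$. This is a complete CAT(0) space, with geodesics $s\mapsto F^*e^{s\diag l}F$. By the
minimax principle, the logarithm of the $j$th eigenvalue of $q^{-1}h$ is a $1$-Lipschitz
function of $h$.

Write $h=T^*T$ with $T$ lower triangular, and set $\varpi(h)=(\log|T_{ii}|^2)_i$. The map
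$\varpi:\cP\to\R^k$ is $1$-Lipschitz, by Weyl's inequalities between the eigenvalues and the
singular values of the triangular matrix $T'T^{-1}$.

\subsubsection*{The cones}

The space $X$ consists of the rays $\gamma(s)=B^*e^{s\diag b}B$, $s\ge0$, modulo bounded
distance. Its metric is
$$
d(\gamma,\gamma')=\lim_{s\to\infty}s^{-1}\dist\big(\gamma(s),\gamma'(s)\big)\,.
$$
For each $B$, the map $b\mapsto[B,b]$ is an isometric embedding of $\R^k$.

Given an ultrafilter, $\hX$ consists of the sequences $h_N\in\cP$ with $\dist(1,h_N)=O(N)$. Its
metric is $\lim N^{-1}\dist(h_N,h'_N)$, and sequences at distance zero are identified.

Both $X$ and $\hX$ are complete CAT(0) spaces. The map $\gamma\mapsto(\gamma(N))_N$ embeds $X$
isometrically in $\hX$. Its image is therefore closed and convex, so the nearest point
projection onto it is $1$-Lipschitz. The limit of $N^{-1}\varpi(h_N)$ defines a $1$-Lipschitz map
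$\varpi:\hX\to\R^k$, and $\varpi[B,b]=b$ for lower triangular $B$.

\subsubsection*{Energy}

For a locally Lipschitz map $u$ from a planar domain to a metric space,
$$
|\nabla u(z)|^2=\frac1\pi\int_0^{2\pi}\lim_{\ep\to0}\frac{d\big(u(z+\ep e^{i\theta}),u(z)\big)^2}{\ep^2}\,d\theta\,.
$$
The limit exists almost everywhere \cite{Ki}. For maps to $\R^k$, this is the usual squared
norm of the gradient.

\subsubsection*{Two inequalities}

Let $a,b,a',b'$ be points of a CAT(0) space. Let $a_s$ be the point at fraction $s$ of the
geodesic from $a$ to $b$, and define $a'_s$ similarly. Then
\begin{equation}\label{quad}
d(a,b')^2+d(a',b)^2\le d(a,b)^2+d(a',b')^2+d(a,a')^2+d(b,b')^2
\end{equation}
and, for $s,s'\in[0,1]$,
\begin{multline}\label{glue}
d(a_s,a'_{s'})^2+d(a_{1-s},a'_{1-s'})^2\le d(a,a')^2+d(b,b')^2\\
-(s'-s)\Big((1-2s')\,d(a',b')^2-(1-2s)\,d(a,b)^2\Big)\,.
\end{multline}
By Reshetnyak's theorem \cite{R}, the quadrilateral $abb'a'$ is the image of a convex planar
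quadrilateral with the same side lengths under a $1$-Lipschitz map. So it suffices to check
both inequalities in the plane. There the right side exceeds the left by $|c|^2$ and by
$(s+s'-2ss')|c|^2$ respectively, where $c=b-a-b'+a'$.

\end{document}
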